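\documentclass[12pt]{article}
\usepackage{amssymb,amsfonts,amsthm,amsmath}

\newcommand{\C}{\mathbb{C}}\newcommand{\R}{\mathbb{R}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\lb}{\lambda}\newcommand{\Lb}{\Lambda}
\newcommand{\om}{\omega}\newcommand{\Om}{\Omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\cH}{\mathcal{H}}\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}\newcommand{\cW}{\mathcal{W}}
\newcommand{\bx}{\mathbf{x}}\newcommand{\by}{\mathbf{y}}
\newcommand{\bu}{\bullet}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Ent}{Ent}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{K\"ahler--Einstein Metrics with Large Cone Angles
on Abelian Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $D$ be an ample effective real divisor on an abelian variety of any dimension.
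We prove that for almost every $t>0$ there is a weak conical K\"ahler--Einstein metric
with $\Ric\om_t=\om_t-t[D]$. The cone angles exceed $2\pi$ and may be arbitrarily large,
and nothing is assumed about the singularities or the symmetries of $D$. For large $t$ the
Ding functional is unbounded below. We describe its low levels by simplicial algebraic
varieties, and we use mixed Hodge theory to find a min-max class.
\end{abstract}

\section{Introduction}

Let $X$ be a compact complex manifold of dimension $n$ with K\"ahler form $\om$, and let
$\phi\neq0$ be a holomorphic section of a hermitian line bundle. For $\lb>0$ consider the equation
\begin{equation}\label{phieq}
(\om+dd^cu)^n=|\phi|^2e^{-\lb u}\,\om^n .
\end{equation}
When $n=1$, an affine change of the unknown and a rescaling of $\lb$ turn it into
$\Delta v+|\phi|^2e^{2v}-\lb=0$, which includes the problem of prescribing the curvature
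$|\phi|^2$ on the sphere. In all dimensions, equations of this type govern Einstein metrics of
positive curvature with cone angles larger than $2\pi$. Given an effective real divisor
$D=\sum a_jD_j$ and $t>0$, one looks for a closed positive $(1,1)$-current $\om_t$ with
continuous local potentials, which is a smooth K\"ahler form outside $D$ and satisfies
\begin{equation}\label{KEeq}
\Ric\om_t=\om_t-t[D]
\end{equation}
in the sense of currents. If $s_j$ is a local equation of $D_j$, the density of $\om_t^n$ is then
a positive continuous multiple of $\prod|s_j|^{2ta_j}$. We call $\om_t$ a \emph{weak conical
K\"ahler--Einstein metric} with angle $2\pi(1+ta_j)$ along $D_j$.

On Riemann surfaces much is known. Troyanov \cite{Tr} found solutions by minimization, in the range
where the energy is coercive. The first min-max solutions beyond that range were obtained in
\cite{ST,DJLW}, and Djadli \cite{Dj} treated all non-critical $\lb$ for positive weights by means of
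spaces of formal barycenters. For weights with zeros, Bartolucci, De Marchis and Malchiodi \cite{BDM}
and Chen and Lin \cite{CL} proved that in positive genus there is a solution for every $\lb$ outside a
discrete set. In particular, on an elliptic curve \eqref{KEeq} is solvable for every $D\neq0$ and all $t$
outside a discrete set. Some values of $t$ must be excluded \cite{LW}.

For $n\geq2$ the theory is well developed when the angles are smaller than $2\pi$
\cite{Be,BBEGZ,BBJ,GP,JMR}. There the Ding functional is convex along geodesics and all solutions are
minimizers. For larger angles convexity is lost. Minimizers still exist when the stability threshold is
greater than one \cite{Zh,DZ}. However, Fujita's computation \cite{Fu} for the blow-up of a point outside
$D$ shows that this forces $\int_X\om_t^n\leq(n+1)^n$, so minimization reaches only a bounded range of angles.
Saddle points for the complex Monge--Amp\`ere operator were recently studied in \cite{CLMZ}, under a growth
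condition dictated by the Moser--Trudinger inequality; see also \cite{DWZ} for that inequality and the
associated mean field equation. Apart from examples coming from products, branched covers or symmetry, we know
of no existence theorem for \eqref{KEeq} with $n\geq2$, prescribed $D$ and large $t$. The methods used on surfaces
do not carry over directly, because mass can concentrate along subvarieties of any dimension, and the cost of
concentrating at a finite set depends on the position of its points.

Our starting point is the work of Gon\c calves \cite{Go} on \eqref{phieq} over $S^2$. He replaces $\phi$ by a
class in the dual cohomology group. For the dual problem the theory of holomorphic extensions \cite{BG} gives
a solution exactly when the class is stable, and the unstable classes form an increasing family of algebraic sets.
A degree argument then solves \eqref{phieq} for every $\phi$ until the first unstable class appears, and at that
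threshold for certain symmetric $\phi$.

We carry this idea to all dimensions and past every threshold. Our main result is that \emph{on an abelian
variety, equation \eqref{KEeq} has a solution for every ample effective real divisor $D$ and almost every $t>0$}.
Ampleness is necessary, since $\om_t$ lies in the class of $tD$. Likewise, \eqref{phieq} is solvable on an abelian
variety for every $\om$, every $\phi$ and almost every $\lb>0$. Up to the size of the exceptional set, this extends the
theorem of \cite{BDM,CL} from elliptic curves to all abelian varieties.

The proof has two main steps. First, by a theorem of Berndtsson \cite{Bn}, the norm of a dual class is
logarithmically convex along geodesics. We deduce that the finite sets at which mass can concentrate form a
simplicial \emph{algebraic} variety, which takes the place of the formal barycenters. We cannot compute this
variety. Second, we show that it nevertheless has a non-zero homology class which can be represented away from any
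given divisor. The difficulty is that $D$ destroys the translation symmetry, and that removing a divisor may kill
all reduced homology, as it does on $S^2$. We overcome this by working in the quotient $H^\ast/F^1$ of the Hodge
filtration. In that quotient Borel's localization argument \cite{Bo} still works for an abelian variety, while the
removal of the divisor has no effect. The solutions are then produced by Struwe's monotonicity trick \cite{ST}, with
the Ricci iteration \cite{Ru,BBEGZ} in the role of a gradient flow.

Section 2 gathers the tools we use. In section 3 we introduce the unstable configurations and prove their basic
properties, which are stated in Lemma \ref{structure}. In section 4 we study their topology and derive the existence
results, Theorems \ref{main} and \ref{KE}.

\section{Basics on Potentials, Bergman Kernels and Hodge Structures}

From now on $X$ is an abelian variety of dimension $n$ and, unless otherwise stated, $\om$ is a translation
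invariant K\"ahler form. We write $dx$ for the Haar probability measure and $\BB(x,r)$ for the balls of $\om$.
We take $dd^c=\frac i{2\pi}\partial\bar\partial$, and the Ricci form of a volume form $f\,dx$ is $-dd^c\log f$.

\subsection{Potentials and Energy}

Let $\cH$ be the convex set of continuous $\om$-plurisubharmonic ($\om$-psh) functions, with the uniform topology.
Put $V=\int_X\om^n$, $\om_u=\om+dd^cu$, and
\begin{equation*}
\MA(u)=\frac{\om_u^n}V,\qquad E(u)=\frac1{(n+1)V}\sum_{k=0}^n\int_Xu\,\om_u^k\wedge\om^{n-k}.
\end{equation*}
The energy $E$ is concave, non-decreasing and invariant under translations of $X$. It satisfies $E(u+c)=E(u)+c$ for
constants $c$, so it is continuous on $\cH$. Both $E$ and $\MA$ extend to the space $\cE^1$ of $\om$-psh functions
of finite energy. We also set
\begin{equation*}
J_v(u)=E(v)-E(u)+\int_X(u-v)\MA(v)\ \geq0,\qquad J=J_0 .
\end{equation*}

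The following facts are known.
\begin{lem}\label{facts}
{\rm(a)} The difference $\sup u-\int_Xu\,dx$ is bounded on $\cH$, and
$J(\theta u)\leq\theta^{1+1/n}J(u)$ for $0\leq\theta\leq1$.

\noindent{\rm(b)} Let $S\subset\C$ be a closed disc or annulus. A continuous map $\partial S\to\cH$ has a unique
continuous extension $\zeta\mapsto u_\zeta$ to $S$ which, as a function on the interior of $S\times X$, is $\om$-psh and
solves $(\om+dd^cu)^{n+1}=0$. The extension is $1$-Lipschitz in the boundary data for the uniform norms, and
$E(u_\zeta)$ is harmonic in $\zeta$.

\noindent{\rm(c)} If $f\in L^2$ is a probability density, there is a unique $u\in\cE^1$ with $\MA(u)=f\,dx$ and
$\sup u=0$. It belongs to $\cH$, and $f\mapsto u$ is continuous from $L^2$ to $\cH$.

\noindent{\rm(d)} The set $\{u\in\cE^1:\sup u=0,\ E(u)\geq-C\}$ is compact in $L^1$. For every $\lb>0$ the map
$u\mapsto e^{-\lb u}$ is continuous from this set to $L^2$.

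\noindent{\rm(e)} Let $u_j,v_j\in\cH$ have supremum $0$. Assume that the measures $\MA(v_j)$ have bounded entropy
with respect to $dx$ and that $J_{v_j}(u_j)\to0$. Then there is $v\in\cE^1$ such that, along a subsequence,
$\MA(v_j)\to\MA(v)$ weakly, $u_j\to v$ in $L^1$, and $E(u_j)\to E(v)$.
\end{lem}

The inequality in (a) is Ding's \cite{Di}. For smooth families of K\"ahler potentials, (b) is in \cite{Ch,Bk} and
\cite[Proposition 6.2]{BBGZ}; the continuous case follows by convolution and the maximum principle. Part (c) is due to
Ko\l odziej \cite{Ko}; see \cite[\S1]{BBEGZ} for the uniqueness in $\cE^1$ and for (d). Part (e) combines two results
of \cite[\S\S1--2]{BBEGZ}. Sets of bounded entropy are compact in the strong topology, so a subsequence of $v_j$ converges
strongly to some $v$. Aubin's functional $I(u,v)\leq(n+1)J_v(u)$ satisfies a quasi-triangle inequality, so $u_j$ converges
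strongly to $v$ as well.

Apply (b) to the annulus $1\leq|\zeta|\leq e$, with constant data $u,v\in\cH$ on the two boundary circles. The solution
depends only on $\log|\zeta|\in[0,1]$ and is called the \emph{geodesic} from $u$ to $v$. Geodesics depend continuously on
their end points. Hence a non-empty subset of $\cH$ which contains the geodesic between any two of its points is contractible.

\subsection{Dual Classes and the Bergman Kernel}

Fix $\Lb>0$. We shall work with $0<\lb<\Lb$, and let $\Lb\to\infty$ at the very end. Choose a function $\rho\leq0$ on $X$,
smooth outside the origin and equal to $2n\log|z|$ near it, and a constant $A$ with $dd^c\rho\geq-A\om$. Then choose a very
ample line bundle $L$ with a smooth hermitian metric of curvature at least $(\Lb+A+1)\om$. For $u\in\cH$ and $s\in H^0(X,L)$ put
\begin{equation*}
\|s\|^2_{\lb u}=\int_X|s|^2e^{-\lb u}dx,\qquad B_{\lb u}(x)=\sup_{s\neq0}\frac{|s(x)|^2}{\|s\|_{\lb u}^2}>0 .
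\end{equation*}
By Serre duality, evaluation at $x$ is a class in $H^{0,n}(X,L^\ast)$, defined up to a unit scalar, and the Bergman kernel
$B_{\lb u}(x)$ is its squared norm. These are the only dual classes we shall need. The estimates below are those used in
Demailly's approximation theorem \cite{Dm}.

\begin{lem}\label{bergman}
The following hold, with positive constants independent of $u\in\cH$ and $x\in X$.

\noindent{\rm(a)} $\int_XB_{\lb u}\,e^{-\lb u}dx=N$, where $N=\dim H^0(X,L)$.

\noindent{\rm(b)} For small $r>0$ and every holomorphic function $f$ on $\BB(x,r)$,
\begin{equation*}
B_{\lb u}(x)\int_{\BB(x,r)}|f|^2e^{-\lb u}\ \geq\ c_r|f(x)|^2 .
\end{equation*}

\noindent{\rm(c)} If $\sup u=0$, then $\sqrt{B_{\lb u}}$ is $C$-Lipschitz and $\sup B_{\lb u}\geq c$.

\noindent{\rm(d)} Let $u_\zeta$ be as in Lemma \ref{facts}{\rm(b)}. Let $x(\zeta)$ be holomorphic, with values in an open set on
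which $L$ has a holomorphic frame of squared norm $e^{-\psi}$. Then $\log B_{\lb u_\zeta}(x(\zeta))+\psi(x(\zeta))$ is subharmonic.
\end{lem}
\begin{proof}
(a) The kernel is $\sum|s_k|^2$, for any orthonormal basis $s_k$.

(b) Take a holomorphic frame $s_0$ on $\BB(x,r)$ with $C^{-1}\leq|s_0|\leq C$, and a cut-off function $\chi$ supported in this ball
and equal to $1$ on $\BB(x,r/2)$. The canonical bundle is trivial, and the metric of $L$ multiplied by $e^{-\lb u-\rho(\cdot-x)}$ has
curvature at least $\om$. The H\"ormander--Demailly estimate \cite{Dm} gives $w$ with $\bar\partial w=fs_0\,\bar\partial\chi$ and
\begin{equation*}
\int_X|w|^2e^{-\lb u-\rho(\cdot-x)}\leq C_r\int_{\BB(x,r)}|f|^2e^{-\lb u}.
\end{equation*}
Near $x$ the section $w$ is holomorphic and the weight is not integrable, so $w(x)=0$. Now test $B_{\lb u}(x)$ with the holomorphic
section $\chi fs_0-w$.

(c) Since $u\leq0$, the unit ball of $\|\cdot\|_{\lb u}$ lies in that of $\|\cdot\|_0$, on which the functions $|s|$ are uniformly
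Lipschitz. If $u(x)=0$, the Ohsawa--Takegoshi theorem \cite{Dm} gives a holomorphic $f$ on a ball of fixed radius about $x$, with $f(x)=1$
and $\int|f|^2e^{-\lb u}\leq C$. Apply (b).

(d) After a convolution in $(\zeta,x)$ we may assume that the family is smooth. The metric of $L$ multiplied by $e^{-\lb u_\zeta}$ has
semipositive curvature on the product. By \cite[Theorem 1.2]{Bn}, the trivial bundle with fiber $H^0(X,L)$ and norms $\|\cdot\|_{\lb u_\zeta}$
is Nakano semipositive. Hence the logarithm of the norm of any holomorphic section of its dual is subharmonic. Evaluation at $x(\zeta)$ in the
given frame is such a section.
\end{proof}

\subsection{Simplicial Varieties}

Homology and cohomology are taken with complex coefficients. The homology of a simplicial space $Y_\bu$ is that of the total complex of the
singular chains of the spaces $Y_p$. For a simplicial variety it is also the homology of the geometric realization $|Y_\bu|$. Reduced homology is
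defined by the augmented complex, so that $\tilde H_{-1}(\emptyset)=\C$.

We use the following results of Deligne \cite[II, \S3; III, \S\S5--6, 8]{De}. The cohomology of a simplicial complex algebraic variety, or of a pair
of them, carries a functorial mixed Hodge structure with $F^0H^\ast=H^\ast$. Cup products, the K\"unneth isomorphism, the exact sequence of a pair and the
spectral sequence $H^q(Y_p)\Rightarrow H^{p+q}(Y_\bu)$ respect these structures. Morphisms of mixed Hodge structures are strict for $F$. Every projective
variety has a proper hypercovering by smooth projective varieties. Proper hypercoverings are preserved by base change and induce isomorphisms in cohomology.

We write
\begin{equation*}
G^\ast(Y_\bu)=H^\ast(Y_\bu)/F^1H^\ast(Y_\bu),
\end{equation*}
and similarly for pairs. By the above, $G^\ast$ is a graded ring which satisfies the K\"unneth formula and has long exact sequences. Moreover, \emph{a morphism
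of simplicial varieties which induces an isomorphism on $G^\ast$ in each simplicial degree induces an isomorphism on $G^\ast$}.

\begin{lem}\label{birational}
If $Y$ is smooth and projective and $Y^\circ\subset Y$ is Zariski open and dense, then $G^\ast(Y)\to G^\ast(Y^\circ)$ is an isomorphism.
\end{lem}
\begin{proof}
Take a resolution $Y'\to Y$ which is an isomorphism over $Y^\circ$ and such that $Y'-Y^\circ$ is a normal crossing divisor. The logarithmic de Rham complex gives
$G^k(Y^\circ)=H^k(Y',\mathcal O)$ \cite[II, 3.2.13]{De}. The pull-back $H^k(Y,\mathcal O)\to H^k(Y',\mathcal O)$ is an isomorphism, by birational invariance.
\end{proof}

\subsection{The Variational Setting}\label{setting}

Let $K,\kappa\geq0$ be continuous functions on $X$, both positive on a non-empty Zariski open set $U$, and assume that $\mu=K\,dx$ is a probability measure. We treat
\eqref{phieq} and \eqref{KEeq} together, through the equation
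\begin{equation}\label{geneq}
\MA(u)=\nu_\lb(u),\qquad\text{where}\quad\nu_\lb(u)=\frac{\kappa^\lb e^{-\lb u}\mu}{\int_X\kappa^\lb e^{-\lb u}d\mu}.
\end{equation}
It is the Euler--Lagrange equation of the Ding functional
\begin{equation*}
\cD_\lb(u)=-E(u)-\frac1\lb\log\int_X\kappa^\lb e^{-\lb u}d\mu .
\end{equation*}
This functional is continuous in $(\lb,u)$. By H\"older's inequality it is non-increasing in $\lb$.

By Lemma \ref{facts}(c), the conditions $\MA(R_\lb u)=\nu_\lb(u)$ and $\sup R_\lb u=0$ define a continuous map $R_\lb:\cH\to\cH$. It is one step of the Ricci iteration. We
write $\Ent(\nu)=\int\log(d\nu/d\mu)\,d\nu\geq0$ for the entropy relative to $\mu$.

\begin{lem}\label{descent}
Let $u\in\cH$ and $v=R_\lb u$. Then $\cD_\lb\leq\cD_\lb(u)$ on the line segment from $u$ to $v$, and for $\lb'\geq\lb$
\begin{equation}\label{gain}
\cD_{\lb'}(v)\leq\cD_\lb(u)-J_v(u)-\Big(\frac1\lb-\frac1{\lb'}\Big)\Ent(\nu_\lb(u)).
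\end{equation}
\end{lem}
\begin{proof}
Put $\nu=\nu_\lb(u)=\MA(v)$ and
\begin{equation*}
\mathcal F_{\lb'}(w)=-E(w)+\int_X(w-\log\kappa)\,d\nu+\frac1{\lb'}\Ent(\nu).
\end{equation*}
All terms are finite, because $\kappa^\lb\log\kappa$ is bounded. Jensen's inequality gives $\cD_{\lb'}\leq\mathcal F_{\lb'}$, and substitution gives
$\mathcal F_\lb(u)=\cD_\lb(u)$. The function $\mathcal F_\lb$ is convex on line segments, and $\mathcal F_\lb(u)-\mathcal F_\lb(v)=J_v(u)\geq0$. Both claims follow.
\end{proof}

\section{The Space of Unstable Configurations}

For $0<\lb<\Lb$ define
\begin{equation*}
b_\lb(u,x)=\log B_{\lb u}(x)-\lb E(u).
\end{equation*}
This function is continuous on $\cH\times X$ and does not change when a constant is added to $u$. By Lemmas \ref{facts}(b) and \ref{bergman}(d), it is \emph{convex along
geodesics} for each fixed $x$. For $\bx=(x_0,\dots,x_p)\in X^{p+1}$ set
\begin{equation*}
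\Phi_\lb(\bx)=\inf_{u\in\cH}\ \max_{0\leq i\leq p}b_\lb(u,x_i)\ \in[-\infty,\infty).
\end{equation*}
This is an upper semicontinuous function. We call $\bx$ \emph{unstable} if $\Phi_\lb$ is unbounded below in every neighborhood of $\bx$, and we denote by
$\Sigma_p(\lb)\subset X^{p+1}$ the closed set of unstable configurations. Deleting or repeating an entry of $\bx$ does not increase $\Phi_\lb$. Therefore
$\Sigma_\bu(\lb)$ is a simplicial subspace of $X^{\bu+1}$, whose faces delete entries and whose degeneracies repeat them.

\begin{lem}\label{structure}
{\rm(a)} Each $\Sigma_p(\lb)$ is invariant under simultaneous translation of all entries.

\noindent{\rm(b)} There is $\ep>0$, independent of $p$, such that for every $\bx\in\Sigma_p(\lb)$ some ball of radius $\ep$ contains no entry of $\bx$.

\noindent{\rm(c)} For all $\lb\in(0,\Lb)$ outside a countable set, and for all $p$, the set $\Sigma_p(\lb)$ is algebraic and equals $\{\Phi_\lb=-\infty\}$.
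\end{lem}

We call $\lb$ \emph{regular} if the conclusion of (c) holds for all $p$. Two preliminary lemmas are needed. The first is a version of Kiselman's minimum principle \cite{Ki},
with the space $\cH$ as the real variable.

\begin{lem}\label{qpsh}
On $X^{p+1}$ the function $\Phi_\lb$ is either quasi-plurisubharmonic or identically $-\infty$.
\end{lem}
\begin{proof}
Work in a product of small balls. Let $\psi_i$ be a local weight of $L$ on the $i$-th ball, and put $\Psi(\bx)=\sum\psi_i(x_i)$. It suffices to prove the sub-mean value
inequality for $\Phi_\lb+\Psi$ on each closed holomorphic disc $\bx(\zeta)$, $|\zeta|\leq1$.

Let $g$ be a continuous function on the unit circle with $g(\zeta)>\Phi_\lb(\bx(\zeta))$. Each point of the circle lies in an open arc on which
\begin{equation}\label{selection}
\max_ib_\lb(u_\zeta,x_i(\zeta))<g(\zeta)
\end{equation}
holds with $u_\zeta\in\cH$ independent of $\zeta$. Cover the circle by finitely many such arcs, and on the overlap of two consecutive arcs pass from one potential to the next
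along a geodesic. By convexity we obtain a continuous loop $u_\zeta$ which satisfies \eqref{selection} everywhere. Extend it to the disc by Lemma \ref{facts}(b).

The function $E(u_\zeta)$ is harmonic and the $\psi_i$ are plurisubharmonic. So by Lemma \ref{bergman}(d) the continuous function
$\max_ib_\lb(u_\zeta,x_i(\zeta))+\Psi(\bx(\zeta))$ is subharmonic. Its value at $0$ is at least $(\Phi_\lb+\Psi)(\bx(0))$, and thus
\begin{equation*}
(\Phi_\lb+\Psi)(\bx(0))\leq\frac1{2\pi}\int_{|\zeta|=1}\big(g(\zeta)+\Psi(\bx(\zeta))\big)\,|d\zeta| .
\end{equation*}
Now let $g$ decrease to the upper semicontinuous function $\Phi_\lb(\bx(\zeta))$.
\end{proof}

\begin{lem}\label{lelong}
Let $\lb<\lb'<\Lb$ and $\gamma=2\big(1-(\lb/\lb')^{1/n}\big)>0$. If $\bx\in\Sigma_p(\lb)$ and $\by$ is at distance $d\in(0,1)$ from $\bx$, then
\begin{equation*}
\Phi_{\lb'}(\by)\leq\gamma\log d+C,
\end{equation*}
with $C$ independent of $\by$.
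\end{lem}
\begin{proof}
There are $\bx^j\to\bx$ and $u_j\in\cH$ such that
\begin{equation}\label{sequence}
\sup u_j=0,\qquad\max_ib_\lb(u_j,x_i^j)\to-\infty .
\end{equation}
We claim that $E(u_j)\to-\infty$. Otherwise Lemma \ref{facts}(d) bounds $\int e^{-\lb u_j}$ along a subsequence. Since $L$ has no base points, $B_{\lb u_j}$ is then
bounded away from zero. As $E(u_j)\leq0$, this contradicts \eqref{sequence}.

Define $T>0$ by $e^{-\lb T}=d^2$. Fix $j$ so large that $E(u_j)<-T$, that the maximum in \eqref{sequence} is negative, and that $\bx^j$ is within distance $d$ of $\bx$.
By continuity, the geodesic from $0$ to $u_j$ contains a point $v$ with $\sup v-E(v)=T$. By convexity,
\begin{equation*}
b_\lb(v,x_i^j)\leq\max\{b_\lb(0,x_i^j),0\}\leq C\qquad\text{for all }i.
\end{equation*}
Add a constant to $v$ so that $\sup v=0$ and $E(v)=-T$. The last inequality becomes $B_{\lb v}(x_i^j)\leq Cd^2$, and the Lipschitz bound in Lemma \ref{bergman}(c) gives
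\begin{equation}\label{smallB}
B_{\lb v}(y_i)\leq Cd^2\qquad\text{for all }i.
\end{equation}

Now put $\theta=\lb/\lb'$ and $w=\theta v\in\cH$, so that $\lb'w=\lb v$. Since $J(v)\leq T$, Lemma \ref{facts}(a) yields
\begin{equation*}
-\lb'E(w)\leq\lb'J(w)+C\leq\theta^{1/n}\lb T+C=-2\theta^{1/n}\log d+C .
\end{equation*}
Together with \eqref{smallB} this gives $b_{\lb'}(w,y_i)\leq\gamma\log d+C$ for all $i$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{structure}]
(a) We show that $\bx\in\Sigma_p(\lb)$ if and only if
\begin{equation}\label{MT}
\sup_{u\in\cH}\ \min_i\Big(\lb E(u)+\log\int_{\BB(x_i,r)}e^{-\lb u}\Big)=+\infty\qquad\text{for every small }r>0 .
\end{equation}
This condition does not involve $L$ and is translation invariant. If $y_i\in\BB(x_i,r/2)$, then Lemma \ref{bergman}(b) with $f=1$ shows that the $i$-th bracket in \eqref{MT}
is at least $\log c_{r/2}-b_\lb(u,y_i)$. So unstable configurations satisfy \eqref{MT}. Conversely, let $y_i$ minimize $B_{\lb u}$ on the closure of $\BB(x_i,r)$. By Lemma
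\ref{bergman}(a) the $i$-th bracket is at most $\log N-b_\lb(u,y_i)$. So \eqref{MT} implies that $\bx$ is unstable.

(b) Take $\bx^j$ and $u_j$ as in \eqref{sequence}. Since $E(u_j)\leq0$, we have $B_{\lb u_j}(x_i^j)\to0$. Lemma \ref{bergman}(c) gives sections $s_j$ with
$\|s_j\|_0\leq\|s_j\|_{\lb u_j}=1$ and $\sup|s_j|^2\geq c$. A subsequence converges to a section $s\neq0$ which vanishes at every $x_i$. Scale it so that $\sup|s|=1$. The
Lipschitz constant of $|s|$ is then bounded in terms of $L$ alone. Hence $s$ has no zero in a ball of fixed radius about a maximum point of $|s|$.

(c) It suffices to treat one $p$. Let $Z(\lb)$ be the Zariski closure of $\Sigma_p(\lb)$. We claim that
\begin{equation}\label{sandwich}
Z(\lb)\subset\{\Phi_{\lb'}=-\infty\}\subset\Sigma_p(\lb')\subset Z(\lb')\qquad\text{for }\lb<\lb'.
\end{equation}
Only the first inclusion needs proof, and we may assume $\Phi_{\lb'}\not\equiv-\infty$. By Lemma \ref{qpsh} and Siu's theorem \cite{Si}, the points where $\Phi_{\lb'}$ has Lelong
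number at least $\gamma$ form a closed analytic subset of $X^{p+1}$. This subset is algebraic by Chow's theorem, and it is contained in $\{\Phi_{\lb'}=-\infty\}$. By Lemma
\ref{lelong} it contains $\Sigma_p(\lb)$. This proves \eqref{sandwich}.

If $Z(\lb)=Z(\lb')$ for some $\lb<\lb'$, the four sets in \eqref{sandwich} coincide and the conclusion of (c) holds at $\lb'$. A decreasing sequence of algebraic sets is eventually
constant. Hence for every $\lb$ the family $Z$ is constant on some open interval $(\lb,\lb+\ep_\lb)$, and the conclusion holds at each point of that interval. The intervals attached
to two different exceptional values are therefore disjoint. So there are only countably many such values.
\end{proof}

\begin{rem}
Condition \eqref{MT} says that the Moser--Trudinger inequality with exponent $\lb$ fails even for potentials whose mass is spread near all the $x_i$. If $n=1$ and
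$2m<\lb V<2m+2$, this happens exactly when $\bx$ has at most $m$ distinct entries. One recovers the formal barycenters of \cite{Dj}, and the linear spans of the corresponding dual
classes are the analogues of the strata $\mathbb P^{0,1}_m$ of \cite{Go}. We shall not need any such description.
\end{rem}

\section{Some K\"ahler--Einstein Metrics on Abelian Varieties}

We now relate $\Sigma_\bu(\lb)$ to the Ding functional, find a suitable homology class, and solve the equations.

\subsection{Configurations as a Model for Low Energy}

Fix $\lb\in(0,\Lb)$. For $a\in\R$ and an open set $O\subset X$ define
\begin{align*}
A_a(O)&=\{u\in\cH:\ b_\lb(u,x)<a\text{ for some }x\in O\},\\
\Om_{a,p}(O)&=\{\bx\in O^{p+1}:\ \Phi_\lb(\bx)<a\}.
\end{align*}
The next lemma is a topological form of Dowker's duality for relations \cite{Do}.

\begin{lem}\label{dowker}
There are isomorphisms $\tilde H_\ast(A_a(O))\cong\tilde H_\ast(\Om_{a,\bu}(O))$ which commute with the maps induced by increasing $a$ or $O$.
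\end{lem}
\begin{proof}
Consider the simplicial space
\begin{equation*}
\cW_p=\{(u,\bx)\in\cH\times O^{p+1}:\ b_\lb(u,x_i)<a\text{ for all }i\}.
\end{equation*}
We show that both of its projections induce isomorphisms in homology.

The projection $\cW_p\to\Om_{a,p}(O)$ is onto. Its fibers are geodesically convex, hence contractible. Since $\cW_p$ is open in a product, a homotopy of a disc in the base can be
lifted for a short time from any initial lift, by keeping the $\cH$ component fixed. A map with this property and with contractible fibers is a Serre fibration \cite[Lemma 2.2]{We},
and so a weak equivalence. This holds for each $p$, and therefore $\cW_\bu\to\Om_{a,\bu}(O)$ is a homology isomorphism.

Next let $\tau$ be a singular simplex of $A_a(O)$. The singular simplices of $\cW_p$ over $\tau$ are the $(p+1)$-tuples of lifts of $\tau$ to $\cW_0$. If a lift exists, the complex of
such tuples is a resolution of $\C\tau$. Hence the total complex of $\cW_\bu$ is quasi-isomorphic to the complex spanned by the simplices that lift. The map $\cW_0\to A_a(O)$ has the
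local sections $u\mapsto(u,x)$, so this complex contains all simplices subordinate to some open cover. It is also preserved by barycentric subdivision and by the usual chain homotopy
between subdivision and the identity. It therefore computes $H_\ast(A_a(O))$.
\end{proof}

\subsection{The Translation Group of $X$}

In this subsection $\lb$ is regular and $\Sigma_\bu=\Sigma_\bu(\lb)$. By Lemma \ref{structure} this is a simplicial projective variety on which $X$ acts algebraically. For the Zariski
open set $U$ of subsection \ref{setting} put $\Sigma^U_p=\Sigma_p\cap U^{p+1}$.

\begin{lem}\label{remove}
The restriction $G^\ast(\Sigma_\bu)\to G^\ast(\Sigma^U_\bu)$ is an isomorphism.
\end{lem}
\begin{proof}
It suffices to prove this for each $p$. By translation invariance, the coordinates $x=x_0$ and $y_i=x_i-x_0$ identify $\Sigma_p$ with $X\times Y$, for a projective variety
$Y\subset X^p$. The open subset $\Sigma^U_p$ meets \emph{every} fiber $X\times\{y\}$ in a dense set, namely $U\cap\bigcap_i(U-y_i)$.

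Let $Y_\bu\to Y$ be a proper hypercovering by smooth projective varieties, and let $M_k$ be the preimage of $\Sigma_p^U$ in $X\times Y_k$. By base change, $X\times Y_\bu\to\Sigma_p$
and $M_\bu\to\Sigma_p^U$ are proper hypercoverings. Each $M_k$ is dense in every fiber of $X\times Y_k\to Y_k$. So it is a dense Zariski open subset of the smooth projective variety
$X\times Y_k$. By Lemma \ref{birational}, $G^\ast(X\times Y_k)\to G^\ast(M_k)$ is an isomorphism for all $k$. Hence so is $G^\ast(\Sigma_p)\to G^\ast(\Sigma^U_p)$.
\end{proof}

The next proof detects concentration through Fourier coefficients. For $n=1$ moments were used in a similar way in \cite{BM}.

\begin{lem}\label{localize}
If $\Sigma_\bu$ is not empty, then $G^\ast(\Sigma_\bu)$ is strictly larger than the constants.
\end{lem}
\begin{proof}
Consider the simplicial projective varieties
\begin{equation*}
Q_\bu=X^{\bu+1}/X,\qquad W_\bu=(\Sigma_\bu\times X^{\bu+1})/X,
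\end{equation*}
where $X$ translates all entries, and the projection $\pi:W_\bu\to Q_\bu$. Thus $Q_q\cong X^q$ and $W_q\cong\Sigma_q\times X^q$. The realization $|Q_\bu|$ is the classifying space of
the compact torus $X$, and $|W_\bu|$ is the Borel construction of $|\Sigma_\bu|$. We first find a class $e\in H^\ast(Q_\bu)$ with $\pi^\ast e=0$ whose image in $G^\ast(Q_\bu)$ is not zero.

Take $\ep$ from Lemma \ref{structure}(b). By the Stone--Weierstrass theorem there is a real trigonometric polynomial
\begin{equation*}
P=c_0+\sum_{\xi\in\Xi}c_\xi\,\xi,\qquad c_0>0,\qquad P<0\ \text{ outside }\BB(0,\ep),
\end{equation*}
where $\Xi$ is a finite set of non-trivial continuous characters $X\to S^1$. To a point of $|\Sigma_\bu|$, given by $\bx\in\Sigma_p$ and barycentric coordinates $(t_0,\dots,t_p)$, assign the vector
\begin{equation}\label{moments}
\Big(\sum_it_i\,\xi(x_i)\Big)_{\xi\in\Xi}\in\C^\Xi .
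\end{equation}
This map is continuous and equivariant. If the vector were zero, we would have $\sum t_iP(x_i-y)=c_0>0$ for all $y\in X$. That is false when $\BB(y,\ep)$ contains no $x_i$. So
\eqref{moments} defines a nowhere vanishing section of $\pi^\ast\bigoplus_{\xi\in\Xi}\mathcal L_\xi$, where $\mathcal L_\xi$ is the topological line bundle on $|Q_\bu|$ associated to $\xi$. Therefore
\begin{equation*}
\pi^\ast e=0,\qquad\text{where}\quad e=\prod_{\xi\in\Xi}c_1(\mathcal L_\xi).
\end{equation*}

The ring $H^\ast(Q_\bu)$ is the symmetric algebra on $H^2(Q_\bu)$. The spectral sequence of $Q_\bu$ gives an isomorphism of Hodge structures $H^2(Q_\bu)\cong H^1(Q_1)=H^1(X)$; compare
\cite[III, \S9.1]{De}. Consequently
\begin{equation*}
G^\ast(Q_\bu)\cong\mathrm{Sym}\,H^{0,1}(X),
\end{equation*}
which is an integral domain. The class $c_1(\mathcal L_\xi)$ corresponds, up to sign, to the class of the map $\xi$ in $H^1(X,\mathbb Z)$. This is a non-zero real class, so its $(0,1)$ part is not
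zero. It follows that $e$ has non-zero image in $G^\ast(Q_\bu)$. Hence $\pi^\ast:G^\ast(Q_\bu)\to G^\ast(W_\bu)$ is \emph{not injective}.

Now suppose that $G^\ast(\Sigma_\bu)$ consists of the constants. Let $Q^{(q)}$ be the $q$-skeleton of $Q_\bu$, which is a closed simplicial subvariety, and let $W^{(q)}=\pi^{-1}(Q^{(q)})$. The characteristic
map $Q_q\times\Delta[q]\to Q^{(q)}$ lifts algebraically to $X^{\bu+1}$, because $X^{q+1}\to Q_q$ has an algebraic section. So the pull-back of $W_\bu$ under this map is a product with $\Sigma_\bu$. Excision and
the K\"unneth formula give an isomorphism of mixed Hodge structures
\begin{equation*}
H^\ast(W^{(q)},W^{(q-1)})\cong H^\ast(Q^{(q)},Q^{(q-1)})\otimes H^\ast(\Sigma_\bu),
\end{equation*}
under which $\pi^\ast$ is $\alpha\mapsto\alpha\otimes1$. By our assumption, $\pi^\ast$ is an isomorphism on $G^\ast$ of these pairs. By induction and the five lemma, $G^\ast(Q^{(q)})\to G^\ast(W^{(q)})$ is an
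isomorphism for all $q$. The relative groups above vanish in degrees less than $q$, so in each degree the groups stabilize as $q\to\infty$. Hence $G^\ast(Q_\bu)\to G^\ast(W_\bu)$ is an isomorphism, a contradiction.
\end{proof}

\begin{lem}\label{linking}
For each regular $\lb$ there are $\ell\in\R$ and a reduced singular cycle $\sigma$ in $\{\cD_\lb<\ell\}\subset\cH$ which is not a boundary in $\{\cD_\lb\leq\ell\}$.
\end{lem}
\begin{proof}
We begin by comparing $\cD_\lb$ with $b_\lb$. Since $K\kappa^\lb$ is bounded, Lemma \ref{bergman}(a) gives $\int\kappa^\lb e^{-\lb u}d\mu\leq C/\min B_{\lb u}$, that is,
\begin{equation}\label{lower}
\lb\cD_\lb(u)\geq\min_{x\in X}b_\lb(u,x)-C .
\end{equation}
If $O$ is open and relatively compact in $U$, then $K\kappa^\lb$ is bounded away from zero on a neighborhood of $\overline O$. Lemma \ref{bergman}(b) with $f=1$ gives
\begin{equation}\label{upper}
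\lb\cD_\lb(u)\leq b_\lb(u,x)+C_O\qquad\text{for }x\in O .
\end{equation}

If $\Sigma_\bu$ is empty, then $b_\lb$ is bounded below, and by \eqref{lower} so is $\cD_\lb$. We take $\ell<\inf\cD_\lb$, and for $\sigma$ the cycle $1$ of degree $-1$, whose support is empty.

Otherwise, Lemmas \ref{remove} and \ref{localize} show that $\tilde H^\ast(\Sigma_\bu)\to\tilde H^\ast(\Sigma^U_\bu)$ is not zero. So there are a reduced cycle $\sigma_0$ of $\Sigma^U_\bu$ and a class
$\alpha\in H^\ast(\Sigma_\bu)$ with $\langle\alpha,\sigma_0\rangle\neq0$. The cycle involves finitely many singular simplices. It therefore lies in $\Sigma_\bu\cap O^{\bu+1}$ for some open set $O$ which is
relatively compact in $U$.

As $a\to-\infty$, the open sets $\Om_{a,p}(X)$ form a basis of neighborhoods of $\Sigma_p$. Indeed, $\Phi_\lb=-\infty$ on $\Sigma_p$ because $\lb$ is regular, and $\Phi_\lb$ is bounded below on each compact set
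disjoint from $\Sigma_p$. Being algebraic, $\Sigma_p$ is a deformation retract of arbitrarily small neighborhoods, and so $\varinjlim H^\ast(\Om_{a,p}(X))=H^\ast(\Sigma_p)$. Direct limits are exact, and the spectral
sequence of a simplicial space gives
\begin{equation*}
\varinjlim_{a\to-\infty}H^\ast(\Om_{a,\bu}(X))=H^\ast(\Sigma_\bu).
\end{equation*}
Thus $\alpha$ extends to $\Om_{a_0,\bu}(X)$ for some $a_0$, and $\sigma_0$ is not a boundary there.

By \eqref{lower} and \eqref{upper} we can choose first $\ell$ and then $a<a_0$ so that
\begin{equation*}
A_a(O)\subset\{\cD_\lb<\ell\}\subset\{\cD_\lb\leq\ell\}\subset A_{a_0}(X).
\end{equation*}
The cycle $\sigma_0$ lies in $\Om_{a,\bu}(O)$. Lemma \ref{dowker} turns it into a reduced cycle $\sigma$ of $A_a(O)$ which is not a boundary in $A_{a_0}(X)$.
\end{proof}

\subsection{Applications}

\begin{thm}\label{main}
Let $X$ be an abelian variety of dimension $n$ and let $\om$ be any K\"ahler form on $X$. Let $K,\kappa\geq0$ be continuous functions whose zeros are contained in a divisor. Then for almost every $\lb>0$ there is a
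continuous $\om$-psh function $u$ with
\begin{equation*}
(\om+dd^cu)^n=K\kappa^\lb e^{-\lb u}\,\om^n .
\end{equation*}
In particular, for every $\phi\neq0$ equation \eqref{phieq} is solvable for almost every $\lb>0$.
\end{thm}
\begin{proof}
Write $\om=\om_0+dd^cf$ with $\om_0$ translation invariant. Replacing $u$, $\kappa$ and $K$ by $u+f$, $\kappa e^f$ and $K\om^n/\om_0^n$, we may assume $\om=\om_0$. A constant factor on the right-hand side is absorbed
by adding a constant to $u$. So we may assume that $K\,dx$ has mass one, and it suffices to solve \eqref{geneq} for almost every $\lb\in(0,\Lb)$, with $\Lb$ arbitrary.

Let $\lb_1$ be regular, and take $\sigma$ and $\ell$ from Lemma \ref{linking} at $\lb_1$. The support of $\sigma$ is compact. Hence there is an interval $I=(\lb_0,\lb_1)$ such that $\cD_\lb<\ell$ on this support for
all $\lb\in I$. For $\lb\in I$ set
\begin{equation*}
c(\lb)=\inf_{\partial\Gamma=\sigma}\ \max_{u\in\mathrm{supp}\,\Gamma}\cD_\lb(u),
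\end{equation*}
where $\Gamma$ runs over singular chains of $\cH$. Such chains exist because $\cH$ is convex. (If $\sigma$ has degree $-1$, then $c(\lb)=\inf\cD_\lb$.) Since $\cD_\lb\geq\cD_{\lb_1}$, Lemma \ref{linking} gives
$c(\lb)\geq\ell$. The function $c$ is non-increasing, so it is differentiable almost everywhere. We solve \eqref{geneq} at each $\lb\in I$ where it is differentiable.

There is $M$ such that $c(\lb+\ep)\geq c(\lb)-M\ep$ for all small $\ep>0$. Choose $\Gamma$ with $\partial\Gamma=\sigma$ and $\cD_\lb\leq c(\lb)+\ep$ on its support. The homotopy from $u$ to $R_\lb u$ along line
segments gives a chain $\Pi$ with $\partial\Pi=(R_\lb)_\ast\sigma-\sigma$. By Lemma \ref{descent},
\begin{equation*}
\cD_{\lb+\ep}\leq\cD_\lb<\ell\leq c(\lb+\ep)\qquad\text{on the support of }\Pi .
\end{equation*}
The chain $(R_\lb)_\ast\Gamma-\Pi$ has boundary $\sigma$. Therefore some $u$ in the support of $\Gamma$ satisfies $\cD_{\lb+\ep}(R_\lb u)\geq c(\lb+\ep)$. With $v=R_\lb u$, inequality \eqref{gain} now gives
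\begin{equation*}
J_v(u)+\frac{\ep}{\lb(\lb+\ep)}\Ent(\nu_\lb(u))\leq(M+1)\ep .
\end{equation*}
Both terms on the left are non-negative, and neither changes when a constant is added to $u$. Letting $\ep\to0$, we obtain $u_j,v_j\in\cH$ with supremum $0$ such that
\begin{equation*}
\MA(v_j)=\nu_\lb(u_j),\qquad J_{v_j}(u_j)\to0,\qquad\Ent(\MA(v_j))\leq C .
\end{equation*}
The entropy with respect to $dx$ exceeds $\Ent$ by at most $\log\sup K$, so Lemma \ref{facts}(e) applies. It gives $v\in\cE^1$ with $\MA(v_j)\to\MA(v)$ along a subsequence, and with $u_j\to v$ in $L^1$ and $E(u_j)$
bounded. By Lemma \ref{facts}(d) we have $e^{-\lb u_j}\to e^{-\lb v}$ in $L^2$. Hence $\MA(v)=\nu_\lb(v)$, and $v$ is continuous by Lemma \ref{facts}(c).

It remains to see that the intervals $I$ cover almost all of $(0,\Lb)$. Their union is already the union of countably many of them, so \eqref{geneq} is solvable at almost every point of it. If two regular values lie
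outside this union, their intervals are disjoint. So there are only countably many such values. The values which are not regular are countable too, by Lemma \ref{structure}(c).
\end{proof}

\begin{thm}\label{KE}
Let $X$ be an abelian variety, let $D_1,\dots,D_k$ be distinct prime divisors whose sum is ample, and let $D=\sum a_jD_j$ with real $a_j>0$. Then for almost every $t>0$ there is a weak conical K\"ahler--Einstein metric
$\om_t$ on $X$ with
\begin{equation*}
\Ric\om_t=\om_t-t[D],
\end{equation*}
that is, with angle $2\pi(1+ta_j)$ along $D_j$. The current $\om_t$ has bounded coefficients on $X$, and it is a smooth K\"ahler--Einstein metric outside $D$.
\end{thm}
\begin{proof}
Averaging the current $[D_j]$ over all translations gives an invariant semipositive form $\om_j$ in the class of $D_j$. The sum of these forms is positive by ampleness, and hence so is $\om=\sum a_j\om_j$. Let $s_j$ be
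the canonical section of $\mathcal O(D_j)$, measured with a metric of curvature $\om_j$, and put $\kappa=\prod|s_j|^{2a_j}$. The Poincar\'e--Lelong formula reads $dd^c\log\kappa=[D]-\om$.

By Theorem \ref{main} with $K=1$, for almost every $t$ there is $u\in\cH$ with $\om_u^n=\kappa^te^{-tu}\om^n$. Set $\om_t=t\,\om_u$. Since $\om$ is flat,
\begin{equation*}
\Ric\om_t=-t\,dd^c\log\kappa+t\,dd^cu=\om_t-t[D].
\end{equation*}

For the regularity we use P\u aun's estimate in the form given in \cite[Appendix B]{BBEGZ}. It states that a bounded solution of $\om_u^n=e^{\psi^+-\psi^-}\om^n$, with $\psi^\pm$ quasi-plurisubharmonic and
$e^{-\psi^-}\in L^p$ for some $p>1$, satisfies $\Delta u=O(e^{-\psi^-})$. Here $\psi^+=t\log\kappa$, and $\psi^-=tu$ is bounded. So $\om_u$ has bounded coefficients and $u\in C^{1,\alpha}$. Outside $D$ the right-hand
side of the equation is then positive and H\"older continuous. A solution with bounded Laplacian and such a right-hand side is locally of class $C^{2,\alpha}$ for some $\alpha>0$ \cite{Wa}. Schauder theory now shows that
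$u$ is smooth outside $D$.
\end{proof}

\begin{rem}
Theorem \ref{KE} has a concrete form. Let $\vartheta$ be a theta function on $\C^n$ which defines an ample divisor on $X$, for instance Riemann's theta function for any period matrix. For almost every $t>0$ there is a
continuous plurisubharmonic function $\varphi$ on $\C^n$ such that $|\vartheta|^{2t}e^{-\varphi}$ is periodic and
\begin{equation*}
\det\Big(\frac{\partial^2\varphi}{\partial z_j\partial\bar z_k}\Big)=|\vartheta|^{2t}e^{-\varphi}.
\end{equation*}
When $n=1$ and the divisor is one point, this is the equation $\Delta v+e^v=4\pi t\,\delta_0$ on a torus. On a rectangular torus it has no solution for $t=2$ \cite{LW}. So ``almost every'' cannot be replaced by ``every''.
Nor does the theorem hold on all projective manifolds, since $S^2$ carries no spherical metric with exactly one cone point.
\end{rem}

\begin{rem}
Two matters are not settled here. The first is whether the exceptional set of angles is countable, as it is for $n=1$. Lemma \ref{linking} excludes only countably many values, and the null set comes from the differentiation
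of $c(\lb)$. The second is the finer behaviour of $\om_t$ along $D$. Our angles are defined by the Ricci current, or equivalently by the vanishing order of the volume form, and we do not claim an asymptotic cone model. Some
weak notion is unavoidable: for a smooth ample curve in an abelian surface, the inequalities of Atiyah and LeBrun \cite{AL} exclude Einstein edge-cone metrics in their strict sense for every angle larger than $2\pi$.
\end{rem}

\end{document}
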